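\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\divi}{div}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\aff}{\mathbb A}
\newcommand{\CP}{\mathbb P}

\title{Factorial lower bounds for the torsion order of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary 14M10, 14C25, secondary 14E08, 14G22}

\begin{document}

\begin{abstract}
In characteristic zero, we show that the torsion order of a very general Fano complete intersection of multidegree $(d_1,\dots,d_s)$ is divisible by $(d_1-1)!\cdots(d_a-1)!$ once the codimension $s$ is large compared with $a$, the degrees and the Fano index. If the other equations are quadrics, Rojtman's upper bound is therefore attained at every prime not dividing the degree. In arbitrary codimension we improve the logarithmic bound of Lange--Zhang. We also show that very general hypersurfaces of bidegree $(d,d')$ in $\CP^N\times\CP^M$ have torsion order exactly $d!$ if $d\le N$ and $d'$ and $M$ are large.
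\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$, and let $\delta_X\in \CH_0(X_{k(X)})$ be the class of its generic point. The \emph{torsion order} $\Tor(X)$ is the order of $\delta_X$ modulo the image of $\CH_0(X)$, see \cite{BS83,CL17}. When finite, it annihilates the zero-cycles of degree zero on $X_F$ for every field extension $F/k$. It equals $1$ if $X$ is retract rational, and it divides the degree of every unirational parametrization of $X$.

The specialization method of Voisin \cite{Voi15} and Colliot-Th\'el\`ene--Pirutka \cite{CTP16} shows that $\Tor(X)\neq1$ for many very general Fano varieties. This paper is about the value of $\Tor(X)$. All fields have characteristic zero.

\subsection{Complete intersections}

Let $X\subset\CP^N$ be a smooth complete intersection of multidegree $(d_1,\dots,d_s)$, with all $d_i\geq2$ and with Fano index $r=N+1-\sum d_i\geq1$. Rojtman \cite{Roi80} and Chatzistamatiou--Levine \cite{CL17} proved
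\begin{equation}\label{eq:upper}
\Tor(X)\mid d_1!\cdots d_s!.
\end{equation}

Now let $X$ be very general. Following Koll\'ar \cite{Kol95} and Totaro \cite{Tot16}, Chatzistamatiou--Levine found prime powers dividing $\Tor(X)$ when $r$ is small. Schreieder \cite{Sch21} proved a logarithmic bound for hypersurfaces, refined in \cite{LS25}. Lange--Zhang \cite[Theorem 1.1]{LZ25} extended it to complete intersections:
\begin{equation}\label{eq:LZ}
m\mid\Tor(X)\qquad\text{if}\quad r+m\leq 2^{d_i-m}\ \text{ for some } i.
\end{equation}
Since then, Hotchkiss \cite{Hot26} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ26} have used an obstruction modulo $2$ to show that very general hypersurfaces of degree at least $4$ have nontrivial torsion order in every dimension. Liang--Xu \cite{LX26} extended this conclusion to complete intersections with an equation of degree at least $4$.

The prime powers exhibited in these papers are at most $\max d_i$, which leaves a large gap to \eqref{eq:upper}. Our main result produces factorials, and the contributions of different equations multiply. The degrees may be listed in any order.

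\begin{theorem}\label{thm:main}
Let $X$ be a very general complete intersection of multidegree $(d_1,\dots,d_s)$, with $2\le d_i\le d$ for all $i$, and of Fano index $r\geq1$. Let $1\le a\le s$ and $e=\sum_{i\le a}(d_i-1)$. If $s\geq er+20d^3e^3$, then
$$
(d_1-1)!\cdots(d_a-1)!\ \mid\ \Tor(X).
$$
\end{theorem}

Together with \eqref{eq:upper}, this gives exact values.

\begin{corollary}\label{cor:exact}
In Theorem \ref{thm:main}, assume that $d_{a+1}=\dots=d_s=2$. Then
$$
v_p(\Tor(X))=v_p(d_1!\cdots d_s!)\qquad\text{for every prime } p\nmid\deg X .
$$
\end{corollary}

For example, take multidegree $(16,2,\dots,2)$, any fixed Fano index, and sufficiently many quadrics. The odd part of $\Tor(X)$ is then exactly $3^6\cdot5^3\cdot7^2\cdot11\cdot13$.

The number $\prod(d_i-1)!$ is the largest divisor that one can hope for uniformly in the dimension, because $\Tor(X)$ divides it as soon as $\dim X$ is large compared with the multidegree (Proposition \ref{prop:upper}). The natural question is whether equality then holds. We do not answer it; it includes the open case of cubic hypersurfaces. In particular, we cannot remove the hypothesis on $s$ from Theorem \ref{thm:main}.

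For a single integer $m$ we can improve \eqref{eq:LZ} in every codimension.

\begin{theorem}\label{thm:binomial}
Let $X$ be a very general complete intersection of multidegree $(d_1,\dots,d_s)$ and Fano index $r\geq 1$. Let $2\le m<d_1$, and put
$$
c=d_1-m,\qquad n=\max(m-1,c)+\sum_{i\geq2}(d_i-1).
$$
Then $m$ divides $\Tor(X)$ if
$$
r+\min(m,c+1)\leq\sum_{j=0}^{c}\binom nj .
$$
\end{theorem}

Since $n\geq c$, this contains \eqref{eq:LZ} in characteristic zero. (The theorem of Lange--Zhang also covers positive characteristic prime to $m$, which we do not treat.) For hypersurfaces of degree $20$, for instance, we obtain $17\mid\Tor(X)$ whenever $r\leq693$, while \eqref{eq:LZ} does not apply to $m=17$ for any $r\geq1$.

\subsection{Hypersurfaces in products of projective spaces}

For very general hypersurfaces of bidegree $(d,d')$ in $\CP^N\times\CP^M$ with $N\geq4$ and $d'>M$, Lange--Zhang \cite[Theorem 1.3]{LZ25} show that the torsion order is divisible by every $m\leq d-\log_2N$. Further nontriviality results are in \cite{LX26}. When $d'$ and $M$ are large, we determine the torsion order completely.

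\begin{theorem}\label{thm:product}
Let $2\leq d\leq N$, $d'\geq 50d^24^d$ and $M\geq3d(N+18)$. A very general hypersurface $X\subset\CP^N\times\CP^M$ of bidegree $(d,d')$ satisfies
$$
\Tor(X)=d!.
$$
\end{theorem}

These hypersurfaces are Fano as soon as $M\geq d'$.

\subsection{Outline of the argument}

As in \cite{LS25,LZ25}, we degenerate to an affine scheme $U$ and bound the order of a point in $\CH_0(U_F)$. We do this over $\C_p$, one prime at a time, and our obstruction is a differential form $\omega$ on $U$. It combines Mumford's traces of forms along zero-cycles \cite{Mum68} with Temkin's K\"ahler seminorm \cite{Tem16}. Suppose that $\omega$ has size $1$ at a suitable point of a bounded $p$-adic domain, and size at most $|T|$ on the boundary of that domain. Then the order of the point is divisible by the $p$-part of $T$ (Section \ref{sec:obstruction}). This can be viewed as a quantitative version of the use of forms in characteristic $p$ in \cite{Kol95,Tot16,CL17}.

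The factorial comes from the polynomial $f=\sum_{j=1}^e\frac{e!}{j!}b_jy^j$. With $b_{e+1}=0$, it satisfies
\begin{equation}\label{eq:key}
df=\sum_{j=1}^e\frac{e!}{j!}\,y^j\,(db_j+b_{j+1}dy)+e!\,b_1\,dy .
\end{equation}
So where $df=0$ and $y$ is a unit, the wedge product of the forms $db_j+b_{j+1}dy$ is divisible by $e!$. Along $y=0$ it equals $db_1\wedge\dots\wedge db_e$. In Section \ref{sec:examples} we take sums of such polynomials, and we use further equations to make the form small when the $b_j$ are large. The theorems are deduced in Section \ref{sec:applications}.

\section{Preliminaries}

\subsection{Notations and conventions}

A complete intersection over an algebraically closed field is \emph{very general} if it can be defined by equations whose coefficients are algebraically independent over $\Q$. The torsion order does not change under extensions of algebraically closed fields \cite{CL17}, so for very general members it depends only on the degrees and the ambient space.

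A \emph{valued field} is a field extension $E$ of $\C_p$ with a non-archimedean absolute value extending that of $\C_p$. Its residue field is $\tilde E$. Differentials of valued fields are taken over $\C_p$, and derivations are $\C_p$-linear. A derivation extends uniquely to algebraic extensions, and we keep the same name for the extension.

\subsection{Affine degenerations}

Let $U$ be a closed subscheme of an affine space over an algebraically closed field $k$, given by $s$ equations. A point of $U$ is \emph{regular} if the Jacobian matrix has rank $s$ there. We say that an integer $q\geq1$ \emph{kills} $U$ if $q[P]=0$ in $\CH_0(U_F)$ for all fields $F/k$ and all regular points $P\in U(F)$. The following lemma is a variant of \cite[Lemma 3.8]{LS25}.

\begin{lemma}\label{lem:spec}
\begin{enumerate}
\item Let $\mathcal U$ be given by $s$ equations over $k[[\pi]]$. If $q$ kills the geometric generic fibre, then it kills the special fibre.
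\item Let $X$ be a very general complete intersection of positive dimension in a product of projective spaces, with $\Tor(X)$ finite. Let $U$ be given, in the standard affine chart, by the same number of equations, of multidegrees at most those of $X$. Then $\Tor(X)$ kills $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A regular $F$-point $P$ of the special fibre lifts to $F[[\pi]]$ by Hensel's lemma. The field $\bigcup_jF((\pi^{1/j}))$ contains an algebraic closure of $k((\pi))$. Hence $q$ annihilates the class of the lifted point over some $F((\pi^{1/j}))$. The specialization homomorphism \cite[\S20.3]{Ful98} sends this class to $[P]$.

(2) Add to each equation $\pi$ times a polynomial of the full multidegree, choosing all new coefficients in $k[[\pi]]$ and algebraically independent over $k(\pi)$. By (1), we may then assume that $U$ is the affine part of $X$. Choose a closed point $P'\in X\setminus U$. For $P\in U(F)$ we have $\Tor(X)([P]-[P'])=0$ on $X_F$, and we restrict this relation to $U_F$.
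\end{proof}

\subsection{The K\"ahler seminorm}

Let $E$ be a valued field. Following \cite{Tem16}, for $\eta\in\Omega^n_E$ we put
$$
\|\eta\|=\inf\Big\{\max_j|a_j|\ :\ \eta=\sum_ja_j\dlog f_{j1}\wedge\dots\wedge\dlog f_{jn}\Big\},
$$
where the sums are finite, $a_j\in E$ and $f_{ji}\in E^*$. This is an ultrametric seminorm, with $\|df\|\leq|f|$ and $\|\eta\wedge\eta'\|\le\|\eta\|\|\eta'\|$. It does not increase under extensions of valued fields.

Call a derivation $D$ of $E$ \emph{contracting} if $|Da|\leq|a|$ for all $a\in E$. Such a derivation extends to a contracting derivation of the completion. If $E(u)$ carries a Gauss norm of any radius, then $u\partial_u$ is contracting, and so is the extension of $D$ with $Du=0$.

\begin{lemma}\label{lem:trace}
Let $D_1,\dots,D_n$ be contracting derivations of a complete valued field $E_0$, and let $E/E_0$ be finite. For all $\eta\in\Omega_E^n$,
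$$
\big|\Tr_{E/E_0}\eta(D_1,\dots,D_n)\big|\leq\|\eta\|.
$$
\end{lemma}

\begin{proof}
It suffices to show $|\Tr(aJ)|\le|a|$ for $a,f_1,\dots,f_n\in E^*$ and $J=\det(D_if_j/f_j)$. Adjoin a variable $u$ with $D_iu=0$, and put $D_0=u\partial_u$. The rule
$$
\ell\{g_0,\dots,g_n\}=\det(D_ig_j/g_j)_{0\le i,j\le n}
$$
defines homomorphisms on the Milnor groups $K^M_{n+1}$ of $E_0(u)$ and of its finite extensions. Over a Galois closure, the norm $N$ in Milnor $K$-theory becomes the sum of the conjugates \cite[\S7.3]{GS06}. Hence $\ell\circ N=\Tr\circ\,\ell$, and so
$$
\ell\big(N\{1+au,f_1,\dots,f_n\}\big)=\Tr\frac{auJ}{1+au}=\sum_{j\geq1}(-1)^{j-1}\Tr(a^jJ)\,u^j .
$$
Give $E_0(u)$ the Gauss norm of radius $\rho<|a|^{-1}$. The series converges for this norm. The left side has norm at most $1$, since all $D_i$ are contracting. Thus $|\Tr(aJ)|\rho\leq1$, and we let $\rho$ tend to $|a|^{-1}$.
\end{proof}

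\subsection{Forms on tori}\label{sec:tori}

Our tori are presented by a finite set of invertible coordinates $x$. Some of these are grouped into disjoint \emph{blocks}, and for each block we impose the \emph{block equation} that the product of its coordinates is $1$. Let $\Lambda$ be the character lattice and $[x]\in\Lambda$ the class of $x$. Omitting any one coordinate from each block leaves a basis of $\Lambda$. We fix one such choice $x_1,\dots,x_n$ and call these the \emph{free coordinates}.

Fix a point of the torus over a valued field $E$. Every block contains a coordinate of absolute value at most $1$, so
\begin{equation}\label{eq:basis}
\text{the classes $[x]$ with $|x|>1$ are part of a basis of $\Lambda$.}
\end{equation}
We give $\Lambda_E=\Lambda\otimes E$ the maximum norm in any basis of $\Lambda$. The $E$-linear map $\dlog\colon\Lambda_E\to\Omega^1_E$, $[x]\mapsto dx/x$, has norm at most $1$. Nonzero vectors in $\Lambda_E$ are \emph{orthogonal} if, once scaled to norm $1$, they have linearly independent reductions.

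\begin{lemma}\label{lem:wedge}
Let $\theta\colon\Lambda_E\to\Omega_E^1$ be $E$-linear of norm at most $1$, and let $v_1,\dots,v_j$ be orthogonal. Then
$$
\|\theta[x_1]\wedge\dots\wedge\theta[x_n]\|\leq\prod_{i=1}^j\frac{\|\theta(v_i)\|}{\|v_i\|}.
$$
\end{lemma}

\begin{proof}
Scale the $v_i$ to norm $1$ and complete them to a basis of $\Lambda\otimes\mathcal O_E$. The change of basis has determinant of absolute value $1$.
\end{proof}

\section{A $p$-adic obstruction}\label{sec:obstruction}

Let $U$ be an affine scheme of finite type over $\C_p$, and let $\phi=(\phi_1,\dots,\phi_M)\colon U\to\aff^M$ be a finite morphism. For a point $P$ of $U$ over a valued field $E$, write $|\phi(P)|=\max_i|\phi_i(P)|$. We think of $\{|\phi|\le1\}$ as a bounded domain with boundary $\{|\phi|=1\}$. For $\omega\in H^0(U,\Omega^n_{U/\C_p})$, let $\omega(P)\in\Omega_E^n$ be the pullback.

\begin{theorem}\label{thm:obstruction}
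Let $\varepsilon>0$. Assume that $\|\omega(\xi)\|\leq\varepsilon$ for all complete valued fields $E$ and all $\xi\in U(E)$ with $|\phi(\xi)|=1$. Let $F$ be a complete valued field with contracting derivations $D_1,\dots,D_n$, and let $P\in U(F)$ satisfy $|\phi(P)|\leq1$. If $q[P]=0$ in $\CH_0(U_F)$, then
$$
|q|\cdot|\omega(P)(D_1,\dots,D_n)|\leq\varepsilon .
$$
\end{theorem}

\begin{proof}
For a zero-cycle $z$ on $U_F$ with $z_{\bar F}=\sum n_x[x]$, put
$$
\lambda(z)=\sum_{|\phi(x)|\leq1}n_x\,\omega(x)(D_1,\dots,D_n).
$$
By the ultrametric inequality, it suffices to prove $|\lambda(\divi g)|\leq\varepsilon$ for every integral closed curve $C\subset U_F$ and every $g\in F(C)^*$. Let $\bar C$ be the smooth projective model of $C$.

\smallskip
\textbf{Step 1.} \emph{We write $\lambda(\divi g)$ as a sum of residues on a line.}
Give $F'=F(c_1,\dots,c_M)$ the Gauss norm with $|c_i|=1$, and extend it to $\overline{F'}$. Extend $D_1,\dots,D_n$ by $D_jc_i=0$, and put $D_{n+i}=c_i\partial_{c_i}$. Let $\kappa$ be a power of $p$, to be chosen later, and set
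$$
u=\sum_ic_i\phi_i^\kappa\in F'(C),\qquad \gamma=\dlog c_1\wedge\dots\wedge\dlog c_M .
$$
For $x\in C(\bar F)$ we have $|u(x)|=|\phi(x)|^\kappa$. At each point of $\bar C$ that does not lie over $C$, some $\phi_i$ has a pole, because $\phi$ is finite. So $u$ has a pole there too. In particular, $F'(C)$ is finite over $F'(u)$.

Extend $D_1,\dots,D_{n+M}$ to $F'(C)$ by $D_ju=0$, put $D_0=u\partial_u$, and define
$$
\psi=(\dlog g\wedge\omega\wedge\gamma)(D_0,\dots,D_{n+M}),\qquad\Psi=\Tr_{F'(C)/F'(u)}\psi .
$$
Consider $\psi\,du/u$ as a rational $1$-form on $\bar C_{F'}$ relative to $F'$. Let $x$ be an $\overline{F'}$-point of $\bar C$ lying over $C$, with local parameter $\pi$. Two extensions of $D_j$ from $\overline{F'}$ to the function field at $x$ differ by a multiple of $D_0$. We may therefore compute this $1$-form using $\pi$ in place of $u$. Then $D_1,\dots,D_{n+M}$ act coefficientwise on $\overline{F'}((\pi))$, and $\pi\partial_\pi$ maps $\overline{F'}[[\pi]]$ into its maximal ideal. Expanding along $\dlog g$ gives
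$$
\res_x(\psi\,du/u)=\ord_x(g)\,\omega(x)(D_1,\dots,D_n).
$$
We sum over all $x$ with $|u(x)|\leq1$. The compatibility of residues with traces \cite[Ch.~II]{Ser88} yields
$$
\lambda(\divi g)=\sum_{\alpha\in\overline{F'},\ |\alpha|\leq1}\res_{\alpha}(\Psi\,du/u).
$$

\smallskip
\textbf{Step 2.} \emph{We bound this sum by K\"ahler seminorms.}
The sum is the constant coefficient of the Laurent expansion of $\Psi$ on an annulus $1<|u|<\rho$, with $\rho$ close to $1$. By Cauchy's inequality and continuity in the radius, it is bounded by the Gauss norm $|\Psi|$ of radius $1$.

Let $E_0$ be the completion of $F'(u)$ for this norm. The algebra $F'(C)\otimes_{F'(u)}E_0$ is a product of finite field extensions $E$ of $E_0$. Lemma \ref{lem:trace} gives
$$
|\lambda(\divi g)|\leq|\Psi|\leq\max_E\ \|\omega\|_E\,\|\gamma\|_E .
$$

\smallskip
\textbf{Step 3.} \emph{We choose $\kappa$.}
Fix one of the fields $E$, and let $\mu=\max_i|\phi_i|_E$. As $|u|=1$, we have $\mu\geq1$. If $\mu=1$, then $\|\omega\|_E\|\gamma\|_E\leq\varepsilon$ by assumption.

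Suppose that $\mu>1$, say $\mu=|\phi_1|_E$. Then $\sum_ic_i(\phi_i/\phi_1)^\kappa$ reduces to zero in $\tilde E$. The reductions of the $c_i$ are algebraically independent over $\tilde F$, so the reduction of some $\phi_i/\phi_1$ is transcendental over $\tilde F$. Thus the absolute value induced on $F(C)$ extends the Gauss norm of $F(\phi_i/\phi_1)$.

Only finitely many absolute values on $F(C)$ extend the Gauss norm of one of the fields $F(\phi_i/\phi_j)$ with $\phi_i/\phi_j$ nonconstant, and this finite set does not depend on $\kappa$. Hence $\mu\geq\mu_0>1$ and $\|\omega\|_E\leq B$, with $\mu_0$ and $B$ independent of $\kappa$. On the other hand,
$$
\gamma=\frac{du-\kappa\sum_ic_i\phi_i^{\kappa-1}d\phi_i}{c_1\phi_1^\kappa}\wedge\dlog c_2\wedge\dots\wedge\dlog c_M,
$$
so that $\|\gamma\|_E\leq\max(\mu_0^{-\kappa},|\kappa|)$. This is at most $\varepsilon/B$ if $\kappa$ is a sufficiently large power of $p$.
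\end{proof}

\section{Base examples}\label{sec:examples}

In this section the ground field is $\C_p$. For $R\in|\C_p^*|$ and a function $x$, we write $x/R$ for the quotient of $x$ by some constant of absolute value $R$.

\subsection{Sums of divided power polynomials}\label{sec:divided}

Fix integers $e_1,\dots,e_a\geq1$ and $\delta\geq2$, and put
$$
e=\sum_ie_i,\qquad T=\prod_ie_i!,\qquad L=3\delta e,\qquad K=L+a.
$$
Let $p$ be a prime dividing $T$. Then $p\leq e$ and $p^{v_p(T)}\leq p^{e/(p-1)}\leq2^e$. Let $Q$ be the smallest power of $p$ exceeding $\max(2^e,L+1)$. It satisfies
\begin{equation}\label{eq:Q}
|Q|\leq|pT|,\qquad L+2\leq Q\leq e\max(2^e,L+1).
\end{equation}

Let $\nu\geq a$ and $\nu'\geq0$. Take a torus as in \S\ref{sec:tori} in which every coordinate lies in a block of size at most $\delta$, and which has $n\geq e\nu+a\nu'$ free coordinates. Choose pairwise distinct free coordinates
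$$
b_{ijl}\quad\text{and}\quad u_{i\beta}\qquad(1\le i\le a,\ \ 1\le j\le e_i,\ \ 1\le l\le\nu,\ \ 1\le\beta\le\nu').
$$
Let $h_\alpha=\sum_x\gamma_{\alpha x}x$, for $1\le\alpha\le K$, be linear forms in all the coordinates of the torus, such that every minor of $(\gamma_{\alpha x})$ has absolute value $1$. They exist because the residue field of $\C_p$ is infinite.

Adjoin variables $t$, $w_0,\dots,w_K$, $y_1,\dots,y_\nu$ and $z_1,\dots,z_{\nu'}$, and put $h_0=t$. Let $U$ be the affine scheme given by the block equations together with
\begin{align}
w_\alpha^Q-w_\alpha&=t\,h_\alpha^Q &&(0\le\alpha\le K),\label{eq:AS}\\
f_i:=\sum_{l=1}^\nu\sum_{j=1}^{e_i}\frac{e_i!}{j!}\,b_{ijl}\,y_l^j+\sum_{\beta=1}^{\nu'}u_{i\beta}z_\beta^Q&=0&&(1\le i\le a).\label{eq:f}
\end{align}
The variables $z_\beta$ are needed only for Theorem \ref{thm:product}.

\begin{theorem}\label{thm:example}
If $q$ kills $U$, then $v_p(q)\geq v_p(T)$.
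\end{theorem}

\begin{proof}
Define $\theta$ on the basis of $\Lambda$ given by the free coordinates by
$$
\theta[b_{ijl}]=\frac{db_{ijl}+b_{i,j+1,l}\,dy_l}{b_{ijl}}\qquad\text{for }j<e_i,
$$
and by $\theta[x]=\dlog x$ for all other free coordinates $x$. Put
$$
\Theta=\theta[x_1]\wedge\dots\wedge\theta[x_n],\qquad\omega=dt\wedge\Theta,\qquad R=|T|^{-1/L}>1 .
$$
Let $\phi$ consist of the functions $x/R$, $t/R$, $y_lx^{\delta+1}$ and $z_\beta$, where $x$ runs through all coordinates of the torus. Each $x^{-1}$ is a product of other coordinates, and the equations \eqref{eq:AS} are monic in $w_\alpha$. So $\phi$ is finite.

Consider a point of $U$ over a complete valued field $E$ with $|\phi|=1$. We will show that $\|\omega\|\leq|T|$ there. Put
$$
\sigma=\max_x|x|,\qquad\tau=\max(1,|h_0|,\dots,|h_K|).
$$
The block equations and the condition $|\phi|\le 1$ give
$$
1\le\sigma,\tau\leq R,\qquad\sigma^{1-\delta}\leq|x|\leq\sigma,\qquad|y_l|\leq\sigma^{-\delta-1},\qquad|z_\beta|\leq1 .
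$$
Extend $\theta$ linearly to $\Lambda_E$. These inequalities imply
\begin{equation}\label{eq:close}
\|\theta(v)-\dlog(v)\|\leq\sigma^{-1}\|v\|\qquad(v\in\Lambda_E).
\end{equation}
In particular $\theta$ has norm at most $1$, and $\|\Theta\|\leq1$.

\smallskip
\textbf{Step 1.} \emph{We have $\|dt\|\leq\tau^{-L}$.}
If $\tau=1$, this follows from $\|dt\|\leq|t|\leq1$. Otherwise $\tau=|h_\alpha|$ for some $\alpha$. Equation \eqref{eq:AS} gives $|w_\alpha|\leq\tau^{1+1/Q}$ and
$$
h_\alpha^Q\,dt=Qw_\alpha^{Q-1}dw_\alpha-dw_\alpha-Qth_\alpha^{Q-1}dh_\alpha .
$$
Hence $\|dt\|\leq\max(|Q|\tau,\tau^{2-Q})$. Since $v_p(T)\leq L$, we have $\tau^{L+1}\leq R^{L+1}\leq|pT|^{-1}$. So both terms are at most $\tau^{-L}$ by \eqref{eq:Q}.

\smallskip
\textbf{Step 2.} \emph{We have $\|\omega\|\leq\max(\sigma,\tau)^{-L}$.}
If $\tau\geq\sigma$, this follows from Step 1. Suppose that $\tau<\sigma$, and put
$$
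v'_\alpha=\sum_x\gamma_{\alpha x}\,x\,[x]\in\Lambda_E\qquad(1\le\alpha\le K).
$$
Then $\dlog(v'_\alpha)=dh_\alpha$ and $\|v_\alpha'\|\le\sigma$. So \eqref{eq:close} gives $\|\theta(v'_\alpha)\|\leq\tau$.

Let $S$ be the set of coordinates of absolute value $\sigma$, and let $x_0\in S$. The reduction of the vector $(x/x_0)_x$ has support $S$. It is annihilated by the reduction of $(\gamma_{\alpha x})$, because $\tau<\sigma$. The condition on the minors forces $S$ to have more than $K$ elements. Since $\sigma>1$, the classes $[x]$ with $x\in S$ are part of a basis of $\Lambda$ by \eqref{eq:basis}. Using the minors again, we see that $v'_1,\dots,v'_K$ are orthogonal and of norm $\sigma$. Lemma \ref{lem:wedge} gives $\|\Theta\|\leq(\tau/\sigma)^L$, and we conclude by Step 1.

\smallskip
\textbf{Step 3.} \emph{We have $\|\omega\|\leq|T|$.}
If $\sigma=R$ or $|t|=R$, this follows from Step 2. Otherwise $|y_l|=\sigma^{-\delta-1}$ for some $l$, or $|z_\beta|=1$ for some $\beta$. Put
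$$
v_i=\sum_{j,l}\frac{e_i!}{j!}\,b_{ijl}\,y_l^j\,[b_{ijl}]+\sum_\beta u_{i\beta}z_\beta^Q\,[u_{i\beta}]\qquad(1\le i\le a).
$$
The coefficient of $[b_{i,e_i,l}]$ or of $[u_{i\beta}]$ shows that $\|v_i\|\geq\sigma^{1-\delta-(\delta+1)e_i}$. The $v_i$ involve disjoint sets of free coordinates, so they are orthogonal. From $df_i=0$ and \eqref{eq:key} we get
$$
\theta(v_i)=-e_i!\sum_lb_{i1l}\,dy_l-Q\sum_\beta u_{i\beta}z_\beta^{Q-1}dz_\beta .
$$
Thus $\|\theta(v_i)\|\leq|e_i!|\,\sigma$, and
$$
\prod_{i=1}^a\frac{\|\theta(v_i)\|}{\|v_i\|}\leq|T|\,\sigma^{a\delta+(\delta+1)e}\leq|T|\,\sigma^L .
$$
If $\tau\geq\sigma$, Lemma \ref{lem:wedge} gives $\|\Theta\|\leq|T|\tau^L$. If $\tau<\sigma$, we can add $K-a=L$ of the vectors $v'_\alpha$ to $v_1,\dots,v_a$ and keep an orthogonal family. Then again
$$
\|\Theta\|\leq|T|\,\sigma^L(\tau/\sigma)^L=|T|\,\tau^L.
$$
In both cases Step 1 yields $\|\omega\|\le|T|$.

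\smallskip
\textbf{Step 4.} \emph{Conclusion.}
Let $0<\rho<1$, and let $F$ be the completion of $\C_p(t,x_1,\dots,x_n)$ for the Gauss norm with $|t|=\rho$ and $|x_i|=1$. By Hensel's lemma, \eqref{eq:AS} has a solution in $F$ with all $|w_\alpha|<1$. Setting $y=z=0$, we obtain a point $P\in U(F)$ with $|\phi(P)|\leq1$.

This point is regular. Indeed, the Jacobian matrix with respect to the non-free coordinates, the $w_\alpha$ and $y_1,\dots,y_a$ is block triangular. Its first two diagonal blocks are diagonal and invertible. The last one is $(e_i!\,b_{i1l})_{i,l\leq a}$, whose entries are algebraically independent.

Finally, $\omega(P)(t\partial_t,x_1\partial_{x_1},\dots,x_n\partial_{x_n})=t$. Theorem \ref{thm:obstruction} gives $|q|\rho\leq|T|$, and we let $\rho$ tend to $1$.
\end{proof}

\subsection{Fermat--Pfister forms}\label{sec:pfister}

Our second example is a modification of Schreieder's \cite{Sch21}. We use more torus coordinates, and keep only the monomials of low degree in his Fermat--Pfister form. The following lemma is due to him \cite{Sch21}; we include the short proof.

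\begin{lemma}\label{lem:pfister}
Let $E$ be a field in which $-1$ is an $m$-th power, and let $x_1,\dots,x_n\in E^*$. Let $A=\sum_{I\subset\{1,\dots,n\}}Y_I^m\prod_{i\in I}x_i$, where the $Y_I\in E$ are not all zero. In Milnor $K$-theory modulo $m$ we have $\{x_1,\dots,x_n\}=0$ if $A=0$, and $\{x_1,\dots,x_n,A\}=0$ if $A\neq0$.
\end{lemma}

\begin{proof}
The case $n=0$ is clear. For $n\geq1$, write $A=A_0+x_nA_1$ by separating the subsets that contain $n$. We may assume that $\beta=\{x_1,\dots,x_{n-1}\}$ is nonzero. By induction, $A_0$ and $A_1$ are not both zero, and $\beta\cdot\{A_j\}=0$ whenever $A_j\neq0$. If one of them is zero, the claim follows, using $\{x_n,x_n\}=\{x_n,-1\}=0$. Otherwise put $u=-x_nA_1/A_0$. Then $\beta\cdot\{x_n\}=\beta\cdot\{u\}$ and $A=A_0(1-u)$. If $A=0$, then $u=1$. If not, we apply the Steinberg relation.
\end{proof}

Let $2\leq m<d$ and let $p$ be a prime dividing $m$. Put
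$$
c=d-m,\qquad\ell=\lfloor d/m\rfloor,\qquad n_0=\max(m-1,c).
$$
Since $1\le c\leq m\ell-1$, for either value of $n_0$ we have
\begin{equation}\label{eq:exponent}
n_0-\frac cm\leq\ell(m-1)-\frac1m .
\end{equation}
Take a torus as in \S\ref{sec:tori} with free coordinates $x_1,\dots,x_n$, such that $x_1,\dots,x_{n_0}$ are exactly the coordinates that lie in no block. Let $\mu_1=x_1\cdots x_c$ and $\mu_2,\dots,\mu_\nu$ be distinct nonconstant squarefree monomials of degree at most $c$ in the free coordinates. Put $h=p^{-\ell}+\sum_xx^\ell$, where the sum runs over all coordinates. Let $V$ be the closed subscheme of the affine space with coordinates $x$ and $y_1,\dots,y_\nu$ given by the block equations and by
\begin{equation}\label{eq:V}
h^m+\sum_{l=1}^\nu\mu_ly_l^m+p^{-m\ell}x_1\cdots x_{n_0}y_1=0 .
\end{equation}
This equation has degree at most $d$.

\begin{proposition}\label{prop:pfister}
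If $q$ kills $V$, then $v_p(q)\geq v_p(m)$.
\end{proposition}

\begin{proof}
We apply Theorem \ref{thm:obstruction} to the open subscheme $V^\circ=\{x_1\cdots x_{n_0}\neq0\}$ and to $\omega=\dlog x_1\wedge\dots\wedge\dlog x_n$. Let $\phi$ consist of all $x/R$, the $x_i^{-1}/R$ for $i\leq n_0$, and the $y_l/R'$, where $R'\gg R\gg1$. We claim that $\|\omega\|\leq|m|$ at every point with $|\phi|=1$ over a complete valued field $E$. Put $\sigma=\max(|p|^{-1},\max_x|x|)>1$.

\smallskip
\textbf{Case a.} Suppose that $|h|\leq|m\ell|\sigma^\ell$. Then $|h|<\sigma^\ell$, so some coordinate has absolute value $\sigma$. By \eqref{eq:basis}, the vector $v=\sum_xx^\ell[x]$ has norm $\sigma^\ell$. Since $\dlog(v)=dh/\ell$, Lemma \ref{lem:wedge} gives $\|\omega\|\leq|m|$.

\smallskip
\textbf{Case b.} Suppose that $|h|>|m\ell|\sigma^\ell$. Let $A$ be a term of largest absolute value among $h^m$ and the $\mu_ly_l^m$, and put $\eta=p^{-m\ell}x_1\cdots x_{n_0}y_1/A$. From $|y_1|^m\leq|A/\mu_1|$ and \eqref{eq:exponent} we get
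$$
|\eta|\leq|p|^{-m\ell}\,\frac{|x_1\cdots x_{n_0}|}{|x_1\cdots x_c|^{1/m}}\,|A|^{\frac1m-1}
\leq B\,\sigma^{-1/m}\min_{i\leq n_0}\Big(\frac{|x_i|}{\sigma}\Big)^{1/2},
$$
where $B$ depends only on $p$, $m$ and $\ell$.

Choose $R>|p|^{-1}$ with $BR^{-1/m}<|m|^2$. If some $|x|$ equals $R$, or $|x_i|=R^{-1}$ for some $i\le n_0$, the second bound gives $|\eta|<|m|^2$. Otherwise $|y_l|=R'$ for some $l$. All $|x|^{\pm1}$ are bounded in terms of $R$, so $|A|$ tends to infinity uniformly with $R'$. For large $R'$, the first bound again gives $|\eta|<|m|^2$.

By Hensel's lemma, $1+\eta$ is an $m$-th power in $E^*$. We absorb the last term of \eqref{eq:V} into $A$ and obtain a nontrivial zero of $Y_0^m+\sum_l\mu_lY_l^m$. By Lemma \ref{lem:pfister}, the symbol $\{x_1,\dots,x_n\}$ is divisible by $m$ in $K_n^M(E)$. Applying $\dlog$ gives $\|\omega\|\leq|m|$. This proves the claim.

\smallskip
Let $F$ be the completion of $\C_p(x_1,\dots,x_n)$ for the Gauss norm with $|x_i|=1$. Set $y_2=\dots=y_\nu=0$ and multiply \eqref{eq:V} by $p^{m\ell}$. The resulting equation reduces to $1+x_1\cdots x_{n_0}y_1=0$. So Hensel's lemma provides a regular point $P\in V^\circ(F)$ with $|\phi(P)|\leq1$. The relation $q[P]=0$ restricts to $V^\circ_F$, and $\omega(P)(x_1\partial_{x_1},\dots,x_n\partial_{x_n})=1$. Theorem \ref{thm:obstruction} gives $|q|\leq|m|$.
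\end{proof}

\section{Applications and main results}\label{sec:applications}

\subsection{Upper bounds}

Both parts of the next proposition are variants of Rojtman's argument with lines \cite{Roi80,CL17}. The possibility of adapting it to products is raised in \cite{LZ25}.

\begin{proposition}\label{prop:upper}
\begin{enumerate}
\item If a smooth complete intersection $X$ of multidegree $(d_1,\dots,d_s)$ contains a linear space of dimension $\sum_i(d_i-1)$, then $\Tor(X)$ divides $\prod_i(d_i-1)!$. For fixed multidegree, this applies in all large dimensions.
\item If $X\subset\CP^N\times\CP^M$ is a smooth integral hypersurface of bidegree $(d,d')$ with $2\le d\leq N$, then $\Tor(X)$ divides $d!$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F=k(X)$ and let $P\in X(F)$ be the generic point. We use that the common zero locus of at most $j$ forms on $\CP^j_F$ supports a zero-cycle whose degree is the product of their degrees.

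(1) Let $\Pi$ be the linear space and $j$ its dimension. The complement of $\Pi$ in the span of $\Pi$ and $P$ is an affine space $\aff_F^{j+1}$ with origin $P$. On it, the equations of $X$ have degrees at most $d_i-1$ and no constant term. The zero locus in $\CP^j_F$ of their $j$ homogeneous components supports a zero-cycle of degree $q=\prod_i(d_i-1)!$. Its points give lines in $X$ that join $P$ to $\Pi$. Hence $q[P]$ comes from $\CH_0(\Pi_F)=\CH_0(\Pi)$. For the existence of $\Pi$ in large dimension, see \cite{DM98}.

(2) Write $P=(x,b)$. In affine coordinates centred at $x$, the fibre of $X$ over $b$ has an equation $g_1+\dots+g_d$ with $g_j$ homogeneous of degree $j$. The locus $g_1=\dots=g_{d-1}=0$ in $\CP^{N-1}_F$ supports a zero-cycle of degree $(d-1)!$. Each of its points gives, over its residue field, a line in $\CP^N\times\{b\}$ whose intersection class with $X$ is $d[P]$. The resulting $1$-cycle on $(\CP^N\times\CP^M)_F$ is rationally equivalent to $(d-1)!$ times a line $\Gamma$ defined over $k$. Intersecting with $X$ gives $d!\,[P]=(d-1)!\,(X\cdot\Gamma)$.
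\end{proof}

\subsection{Complete intersections}

A complete intersection of multidegree $(d_1,\dots,d_s)$ and Fano index $r$ lies in a projective space of dimension $r-1+\sum_id_i$. It remains to realize the base examples with exactly this number of variables.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $e_i=d_i-1$ for $i\leq a$, and let $p$ be a prime dividing $T=\prod_{i\leq a}e_i!$. Then $d\geq3$ and $e\geq2$. We use \S\ref{sec:divided} with $\delta=d$ and $\nu'=0$. We have $K+1\leq4de$, and \eqref{eq:Q} gives $Q\leq2^{de}$.

First we replace the equations \eqref{eq:AS} by quadrics. By repeated squaring, each of $w_\alpha^Q$ and $h_\alpha^Q$ can be computed with at most $2de$ multiplications. For each multiplication we introduce a new variable and the quadratic equation defining it. Then \eqref{eq:AS} becomes quadratic as well. This changes neither the scheme nor its regular points. Let $A$ be the number of quadratic equations so obtained. It depends only on $K$ and $Q$, it equals the number of the $w_\alpha$ and the new variables together, and
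$$
A\leq4de(4de+1)\leq17d^2e^2 .
$$
In particular $a+A<s$.

We assign the degrees $d_1,\dots,d_a$ to the equations \eqref{eq:f}, and $d_{a+1},\dots,d_{a+A}$ to these quadrics. For each $i>a+A$ we give the torus one block of size $d_i$, whose equation has degree $d_i$. The total number of variables is $\nu+1+A+\sum_{i>a+A}d_i$. It has the required value for
$$
\nu=r-2+e+a+\sum_{i=a+1}^{a+A}(d_i-1).
$$
Then $a\leq\nu\leq r-2+2e+(d-1)A$, and therefore
$$
a+A+e\nu\leq er+deA+2e^2\leq er+20d^3e^3\leq s .
$$
So the torus has at least $s-a-A\geq e\nu$ free coordinates, as \S\ref{sec:divided} requires.

By Lemma \ref{lem:spec}(2), $\Tor(X)$ kills $U$. Theorem \ref{thm:example} gives $v_p(\Tor(X))\geq v_p(T)$. As this holds for every prime $p\mid T$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exact}]
Since $s>a$, the degree of $X$ is even. So a prime $p\nmid\deg X$ is odd and divides no $d_i$. Hence $v_p(\prod_{i\leq a}(d_i-1)!)=v_p(\prod_{i\leq s}d_i!)$, and we combine Theorem \ref{thm:main} with \eqref{eq:upper}.
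\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:binomial}]
Let $p$ be a prime dividing $m$. We use \S\ref{sec:pfister} with $d=d_1$ and with blocks of sizes $d_2,\dots,d_s$. The number of free coordinates is the integer $n$ of the theorem. The number of variables has the required value for
$$
\nu=r-1+d_1-n_0=r-1+\min(m,c+1)\geq1 .
$$
By hypothesis $\nu\leq\sum_{j=1}^c\binom nj$, so there are enough monomials $\mu_l$. By Lemma \ref{lem:spec}(2), $\Tor(X)$ kills $V$. Proposition \ref{prop:pfister} gives $v_p(\Tor(X))\geq v_p(m)$.
\end{proof}

\subsection{Hypersurfaces in products of projective spaces}

Here only one equation is available. We recover the others by degenerating to a normal cone; a degeneration of this kind is also used in \cite{BBPZ26}.

\begin{proof}[Proof of Theorem \ref{thm:product}]
By Proposition \ref{prop:upper}(2), $\Tor(X)$ divides $d!$. Let $p\leq d$ be a prime. We use \S\ref{sec:divided} with $a=1$, $e=d$, $\delta=4$ and $\nu=N$. Then $K=12d+1$, and \eqref{eq:Q} gives $Q\leq7d\,2^d$.

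Put $M'=M-K-2$. The hypothesis on $M$ gives $M'\geq3(dN+K+1)$. Divide $M'$ coordinates into $B$ blocks of size $3$ or $4$. Write the block equations and the equations \eqref{eq:AS} as $g_1=\dots=g_{\nu'}=0$, where $\nu'=B+K+1$. Since $B\le M'/3$, the torus has
$$
M'-B\geq B+M'/3\geq dN+\nu'
$$
free coordinates. So we can form $U$ with this value of $\nu'$.

The scheme $U$ is the special fibre of the family
$$
f_1=0,\qquad g_\beta=\pi z_\beta\quad(1\le\beta\le\nu')
$$
over $\C_p[[\pi]]$. On the generic fibre we can eliminate the $z_\beta$. What remains is the hypersurface
$$
\sum_{l=1}^N\sum_{j=1}^d\frac{d!}{j!}\,b_{1jl}\,y_l^j+\pi^{-Q}\sum_{\beta=1}^{\nu'}u_{1\beta}\,g_\beta^Q=0
$$
in $\aff^N\times\aff^M$, where the first factor has coordinates $y$ and the second has coordinates $x,t,w$. Its degree is $d$ in the first group of variables, and at most $Q(Q+1)+1\leq50d^24^d\leq d'$ in the second.

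By Lemma \ref{lem:spec}(2), $\Tor(X)$ kills the geometric generic fibre. By Lemma \ref{lem:spec}(1), it kills $U$. Theorem \ref{thm:example} gives $v_p(\Tor(X))\geq v_p(d!)$ for every prime $p\le d$, so $\Tor(X)=d!$.
\end{proof}

\begin{thebibliography}{BBPZ26}

\bibitem[BS83]{BS83} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983), 1235--1253.

\bibitem[BBPZ26]{BBPZ26} C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka and Z.~Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[CL17]{CL17} A.~Chatzistamatiou and M.~Levine, \emph{Torsion orders of complete intersections}, Algebra Number Theory \textbf{11} (2017), 1779--1835.

\bibitem[CTP16]{CTP16} J.-L.~Colliot-Th\'el\`ene and A.~Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 371--397.

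\bibitem[DM98]{DM98} O.~Debarre and L.~Manivel, \emph{Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete}, Math. Ann. \textbf{312} (1998), 549--574.

\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GS06]{GS06} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem[Hot26]{Hot26} J.~Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[Kol95]{Kol95} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[LS25]{LS25} J.~Lange and S.~Schreieder, \emph{On the rationality problem for low degree hypersurfaces}, Forum Math. Pi \textbf{13} (2025), e25.

\bibitem[LZ25]{LZ25} J.~Lange and G.~Zhang, \emph{Torsion order and irrationality of complete intersections}, arXiv:2510.24258, version of October 2025.

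\bibitem[LX26]{LX26} J.~Liang and S.~Xu, \emph{Decompositions of the diagonal of complete intersections in products of projective spaces}, arXiv:2611.18966.

\bibitem[Mum68]{Mum68} D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. \textbf{9} (1968), 195--204.

\bibitem[Roj80]{Roi80} A.~A.~Rojtman, \emph{The torsion of the group of $0$-cycles modulo rational equivalence}, Ann. of Math. \textbf{111} (1980), 553--569.

\bibitem[Sch21]{Sch21} S.~Schreieder, \emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021), 241--270.

\bibitem[Ser88]{Ser88} J.-P.~Serre, \emph{Algebraic groups and class fields}, Springer, 1988.

\bibitem[Tem16]{Tem16} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Springer, 2016; arXiv:1410.3079.

\bibitem[Tot16]{Tot16} B.~Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. \textbf{29} (2016), 883--891.

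\bibitem[Voi15]{Voi15} C.~Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\end{thebibliography}

\end{document}
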